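\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{oss}{\textbf{Remark}}

\begin{document}
\title{The Determinant Method and Polynomial Covers of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f\in\Z[T]$ have degree $d$ and let $F\in\Z[X_0,\dots,X_n]$ be a nonsingular form of degree $e$. Bonolis bounded the number of $\x\in\Z^{n+1}$ of size at most $B$ with $F(\x)\in f(\Z)$ by $B^{n+1/(n+2)+\eps}$, and Serre's conjecture predicts a bound with exponent $n$. For $d\geq2^{n+6}$ and $e\geq n2^{n+6}$ we show that this number is $cB^k+O(B^{k-1/8})$, where $k=\lfloor n/2\rfloor+1$ and $c\geq0$. The exponent $k$ is best possible in every dimension. The proof combines a version of the determinant method based on Ramsey's theorem with a bound for the locus swept out by subvarieties of small degree.
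\end{abstract}

\section{Introduction}
Let $n\geq1$, and let $f\in\Z[T]$ and $F\in\Z[X_0,\dots,X_n]$ have degrees $d\geq2$ and $e\geq2$. Writing $|\x|=\max_i|x_i|$, put
\[
N(f,F,B):=|\{\x\in\Z^{n+1}:|\x|\leq B,\ F(\x)\in f(\Z)\}|.
\]
When $F$ is an irreducible form and $V(F)$ is smooth, the polynomial sieve of Bonolis \cite[Theorem 1]{Bon} gives
\begin{equation}\label{eq:bon}
N(f,F,B)\ll_{f,F}B^{n+\frac1{n+2}}(\log B)^{\frac{n+1}{n+2}}.
\end{equation}
Serre's conjecture, as recorded there, predicts the bound $B^n(\log B)^{O(1)}$. In this paper we show that for large degrees the correct exponent is about half of this. We use two tools:
\begin{itemize}
\item[$(i)$] a version of the determinant method of Heath-Brown and Salberger (\cite{HB02}, \cite{Sal23}) which descends through all dimensions at the cost of a single step;
\item[$(ii)$] a bound for the dimension of the locus swept out by the subvarieties of small degree of $f(t)=F(\x)$.
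\end{itemize}
Together they give the following.

\begin{thm}\label{thm:main}
Let $f\in\Z[T]$ have degree $d\geq2^{n+6}$, and let $F\in\Z[X_0,\dots,X_n]$ be a form of degree $e\geq n2^{n+6}$ with $V(F)$ smooth. Put $k=\lfloor n/2\rfloor+1$. There is a constant $c=c(f,F)\geq0$ such that
\[
N(f,F,B)=cB^k+O_{f,F}(B^{k-\frac18}).
\]
One has $c>0$ if and only if there are an affine subspace $\Lambda\subset\Q^{n+1}$ of dimension $k$ and a polynomial $\tau\in\Q[X_0,\dots,X_n]$ such that $f(\tau(\x))=F(\x)$ on $\Lambda$, and $\tau(\x)\in\Z$ for some $\x\in\Lambda\cap\Z^{n+1}$.
\end{thm}

\begin{oss}\label{oss:sharp}
The exponent $k$ cannot be lowered for any $n$. Take $f=T^d$ with $d\mid e$ and
\[
F=X_0^e+\sum_{1\leq i\leq n/2}(X_{2i-1}^e-X_{2i}^e),
\]
adding the term $2X_n^e$ if $n$ is odd. Every $\x$ with $x_{2i-1}=x_{2i}$ for all $i$ (and $x_n=0$ if $n$ is odd) is counted, so $c>0$. For odd $n\geq3$ the condition $d\mid e$ is not needed, as $F=\sum_i(-1)^iX_i^e$ shows. This last form has $\gg B^{n+1-e}$ zeros by Cauchy's inequality, so some lower bound on $e$ in terms of $n$ is necessary.
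\end{oss}

\begin{oss}
Sieve bounds of the strength of \eqref{eq:bon} were extended to more general covers in \cite{BP24} and \cite{BPW}. For $f=T^d$, Heath-Brown and Pierce \cite{HP12} reach the exponent $n$ when $n\geq9$, and go somewhat below it in more variables. For $d\mid e$ and $d\geq4$, Serre's bound follows from the work of Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV}. Diao and Wurzinger \cite{DW} prove an asymptotic formula for a weighted count of the solutions when $n$ is at least about $2^{e+1}$. Theorem \ref{thm:main} treats the opposite range, in which the degrees are exponential in $n$.
\end{oss}

For an upper bound we need neither smoothness nor homogeneity, and the degrees may be arbitrary. Put
\begin{equation}\label{eq:delta}
\delta:=\Big\lceil\frac{d(e-1)}{nd+e}\Big\rceil .
\end{equation}
Thus an integer $\mu$ is less than $\delta$ exactly when $\mu(n+e/d)<e-1$. In particular $\delta=d$ if $e>nd^2$.

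\begin{thm}\label{thm:gen}
Let $f\in\Z[T]$ and $F\in\Z[X_0,\dots,X_n]$ be any polynomials of degrees $d,e\geq2$. Let $F_e$ be the leading form of $F$, and let $\sigma$ be the dimension of the affine cone $\nabla F_e=0$. For every $\eps>0$,
\[
N(f,F,B)\ll_{f,F,\eps}B^{\sigma+1+(n-\sigma)\theta+\eps},\qquad\theta:=\max\{\tfrac12,\ \delta^{-1/(n+1)}\}.
\]
\end{thm}

\begin{oss}
In the setting of \eqref{eq:bon} we have $\sigma=0$, and the exponent $1+n\theta$ is less than $n$ as soon as $n\geq3$ and $\delta\geq6$. If $\delta\geq2^{n+1}$, $d\mid e$ and $n-\sigma$ is even, the exponent in Theorem \ref{thm:gen} is attained by the example of Remark \ref{oss:sharp} in $n+1-\sigma$ variables. On the other hand, our theorems do not improve \eqref{eq:bon} when $d=2$, and we do not prove Serre's conjecture for all degrees.
\end{oss}

The proof of Theorem \ref{thm:main} also applies to a single value of $F$.

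\begin{thm}\label{thm:hyp}
Let $n\geq2$ and $b\in\Z$, and let $F\in\Z[X_0,\dots,X_n]$ be a form of degree $e\geq n2^{n+4}$ with $V(F)$ smooth. Put $k=\lfloor(n+1)/2\rfloor$. There is a constant $c=c(F,b)\geq0$ such that
\[
|\{\x\in\Z^{n+1}:|\x|\leq B,\ F(\x)=b\}|=cB^k+O_{F,b}(B^{k-\frac18}).
\]
\end{thm}

\begin{oss}
The closest earlier work is that of Salberger and Wooley \cite{SW}. They showed that on projective complete intersections of very large degree, the points outside suitable linear spaces are fewer than square-root cancellation would suggest. Our overall strategy, which is to descend to subvarieties of at most half the dimension, is theirs. For equal sums of $s$ powers they require $e\geq(2s-1)^{4s}$, whereas Theorem \ref{thm:hyp} applies for $e\geq(2s-1)2^{2s+3}$. See also \cite{Ver} for smooth hypersurfaces of high degree.
\end{oss}

\subsubsection*{Organization of the paper}
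Section \ref{sec:det} develops the determinant method, and Section \ref{sec:geo} studies the subvarieties of small degree. The three theorems are deduced in Section \ref{sec:proof}.

\section{The determinant method}\label{sec:det}
\subsubsection*{Notation and first bounds}
Implied constants may depend on $f$, $F$ and $\eps$, and $B\geq2$. Let $X\subset\A^{n+2}$ be the hypersurface $f(t)=F(\x)$, and let $\pi(\x,t)=\x$. The map $\pi$ is finite on $X$, and
\begin{equation}\label{eq:t}
|t|\ll(1+|\x|)^{e/d}\qquad\text{on }X(\CC).
\end{equation}
A \emph{variety} is closed and irreducible, and is defined over $\Qb$ unless we say otherwise. For a closed set $Z\subset X$ we write $Z(B)$ for its set of integer points with $|\x|\leq B$. Thus $N(f,F,B)=|\pi(X(B))|$. A \emph{class modulo $q$} is a coset of $q\Z^{n+2}$ in $\Z^{n+2}$.

\begin{defn}
For a variety $Y\subset X$, let $\mu(Y)$ be the product of $\deg\pi(Y)$ and the degree of the map $Y\to\pi(Y)$. We call $Y$ \emph{small} if it is a point or if $\mu(Y)<\delta$.
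\end{defn}

Since $Y$ is a component of $X\cap(\pi(Y)\times\A^1)$, small varieties have degree $O(1)$.

\begin{lem}\label{lem:proj}
Let $Y\subset X$ be a variety over $\Qb$ or $\CC$, of dimension $r\geq1$ and degree $D$. There are linear forms $\uu=(u_1,\dots,u_r)$ in $\x$, with integer coefficients of size $O_D(1)$, such that $\uu:Y\to\A^r$ is finite of degree $\mu(Y)\leq D$ and $|\x|\ll_Y1+|\uu|$ on $Y(\CC)$. In particular, for $1\leq q\leq B$, a class modulo $q$ contains $O_D((B/q)^r)$ points of $Y(B)$.
\end{lem}
\begin{proof}
The projective closure of $\pi(Y)$ meets the hyperplane at infinity in a set $E$ of dimension $r-1$. Choose the $u_i$ successively, so that $u_i$ vanishes on no component of $E\cap\{u_1=\dots=u_{i-1}=0\}$. There are at most $D$ such components, so bounded coefficients suffice. The $u_i$ have no common zero on $E$. Hence $|\x|\ll_Y1+|\uu|$, and $\uu$ is finite of degree $\deg\pi(Y)$ on $\pi(Y)$. By B\'ezout's theorem each fibre of $\uu$ on $Y$ has at most $D$ points, which gives the remaining assertions.
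\end{proof}

When $\mu(Y)\geq2$ one can do better by slicing, as in \cite{Pil}. We use \cite[Theorem 15]{HB02}: if $P\in\Z[S,T]$ is absolutely irreducible and $B_1,B_2\geq2$, then $P$ has
\begin{equation}\label{eq:hb}
\ll_{\deg P,\eps}U^\eps\exp\Big(\frac{\log B_1\log B_2}{\log U}\Big)
\end{equation}
integer zeros with $|S|\leq B_1$ and $|T|\leq B_2$. Here $U$ is the maximum of $B_1^iB_2^j$ over the monomials $S^iT^j$ occurring in $P$.

\begin{lem}\label{lem:half}
Let $Y$ be a small variety of dimension $r\geq1$. Suppose that $\mu(Y)\geq2$, or that $Y$ is not defined over $\Q$. For $1\leq q\leq B$, a class modulo $q$ contains $O((B/q)^{r-1/2}B^\eps)$ points of $Y(B)$.
\end{lem}
\begin{proof}
If $Y$ is not defined over $\Q$, then $Y(B)$ lies in the intersection of $Y$ with a different conjugate, and Lemma \ref{lem:proj} applies to the components of this intersection.

Otherwise take $\uu$ as in Lemma \ref{lem:proj}; it suffices to count the values of $\uu$. Some coordinate has degree at least $2$ over $\Qb(\uu)$. Its minimal polynomial $P(\uu,T)\in\Q[\uu,T]$ is monic in $T$, absolutely irreducible and of bounded degree. By Bertini's theorem $P(\mathbf a+S\mathbf v,T)$ is absolutely irreducible for generic $\mathbf a,\mathbf v\in\A^r$. By Noether's irreducibility theorem this holds whenever $\Phi(\mathbf a,\mathbf v)\neq0$, for a nonzero polynomial $\Phi$ of bounded degree. Fix a bounded integer vector $\mathbf v\neq0$ with $\Phi(\cdot,\mathbf v)\neq0$.

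The values of $\uu$ lie in $O((B/q)^{r-1})$ progressions of difference $q\mathbf v$, and $O((B/q)^{r-1})$ of these values satisfy $\Phi(\uu,\mathbf v)=0$. If a progression contains a vector $\mathbf a$ with $\Phi(\mathbf a,\mathbf v)\neq0$ and $|\mathbf a|\ll B$, we clear denominators in $P(\mathbf a+Sq\mathbf v,T)$ and apply \eqref{eq:hb} with $B_1\asymp B/q$ and $B_2=B^{O(1)}$. Since $U\geq B_2^2$, the progression contributes $O((B/q)^{1/2}B^\eps)$.
\end{proof}

\subsubsection*{One modulus}
The next lemma adapts the $p$-adic determinant method of \cite{HB02}, which goes back to \cite{BP89}, to the degree $\mu$. Constants may depend on $w$ and $\alpha$.

\begin{lem}\label{lem:det}
Let $w\geq1$ and $\alpha>\delta^{-1/w}$. Let $Y\subset X$ be a variety of degree $D$ and dimension $r\leq w$ which is not small. For each $B$ there is a polynomial $J_Y\in\Z[\x,t]$, not vanishing identically on $Y$, of degree $O_D(1)$ and with coefficients of size $B^{O_D(1)}$, with the following property.

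Let $q\geq B^\alpha$ be squarefree, and let $\xi$ be a class modulo $q$ on which $J_Y$ is coprime to $q$. Then there is a polynomial $G_{Y,\xi}$ of degree $O_D(1)$ which vanishes on $Y(B)\cap\xi$ but not on $Y$.
\end{lem}
\begin{proof}
We may assume that $B$ is large in terms of $D$, since otherwise $Y(B)$ has $O_D(1)$ points. If a polynomial of degree at most $D$ vanishes on $Y(B)$ but not on $Y$, we take it as $G_{Y,\xi}$ and put $J_Y=1$.

If not, the space of polynomials of degree at most $D$ vanishing on $Y$ is defined by linear equations with integer coefficients of size $B^{O_D(1)}$. By Cramer's rule it has a basis with integer coefficients of size $B^{O_D(1)}$. Number the coordinates $z_1,\dots,z_{n+2}$ so that $z_1,\dots,z_r$ are algebraically independent on $Y$. For $j>r$, the irreducible relation between $z_1,\dots,z_r,z_j$ has degree at most $D$, and its derivative in $z_j$ does not vanish identically on $Y$. Hence there are basis elements $g_{r+1},\dots,g_{n+2}$ for which
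\[
J_Y:=\det(\partial g_i/\partial z_j)_{i,j>r}
\]
does not vanish identically on $Y$.

Put $\mu=\mu(Y)$ and take $\uu$ as in Lemma \ref{lem:proj}. Choose monomials $b_1,\dots,b_\mu$ of degree less than $\mu$ forming a basis of $\Qb(Y)$ over $\Qb(\uu)$. For an integer $L$, consider the $h=\mu\binom{L+r}{r}$ products of some $b_j$ with a monomial of degree at most $L$ in $\uu$. They are linearly independent on $Y$. Let $\mathcal D$ be the determinant of their values at $h$ points of $Y(B)\cap\xi$. The monomials in $\uu$ have mean degree $rL/(r+1)$, so \eqref{eq:t} gives
\[
|\mathcal D|\ll_{D,L}B^{\frac r{r+1}hL+O_D(h)}.
\]

Let $p\mid q$, and let $z^0$ be one of the $h$ points. Since $p\nmid J_Y(z^0)$, the implicit function theorem expresses all coordinates on $Y(B)\cap\xi$ as power series over $\Z_p$ in the differences $z_i-z_i^0$ with $i\leq r$. These differences are divisible by $p$. Expand $\mathcal D$ multilinearly; only terms involving $h$ distinct monomials in the differences survive. Therefore $q^\nu\mid\mathcal D$, where $\nu$ is the least sum of the degrees of $h$ distinct monomials in $r$ variables. We have
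\[
\nu=\frac r{r+1}h(r!h)^{1/r}+O(h)\geq\frac r{r+1}hL\mu^{1/r}-O(h).
\]

Now $\alpha\mu^{1/r}\geq\alpha\delta^{1/w}>1$. If $L$ is large in terms of $D$, and $B$ is large, it follows that $|\mathcal D|<q^\nu$, so $\mathcal D=0$. Thus the matrix of the values of our $h$ polynomials on $Y(B)\cap\xi$ has rank less than $h$. A nontrivial linear combination of them is the required $G_{Y,\xi}$.
\end{proof}

\subsubsection*{Many moduli}
One would like to apply Lemma \ref{lem:det} again, in the same class $\xi$, to the components of $Y\cap\{G_{Y,\xi}=0\}$. But these components depend on $\xi$ and may be singular there modulo $q$, and passing to a new modulus multiplies the number of classes. For surfaces, Salberger \cite{Sal23} avoids this loss by comparing the auxiliary curves attached to moduli which differ in one prime. We combine his idea with Ramsey's theorem to treat all dimensions at once.

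\begin{prop}\label{prop:cover}
Let $w\geq1$, let $Z\subset X$ be a closed set of dimension at most $w$, and let $\delta^{-1/w}<\alpha<\beta<1$. For large $B$ there is a collection of triples $(q,\xi,Y)$, called \emph{cells}, where $\xi$ is a class modulo $q$ and $Y\subset Z$ is a small variety, such that:
\begin{itemize}
\item[$(i)$] every point of $Z(B)$ lies in $Y\cap\xi$ for some cell;
\item[$(ii)$] only $O(1)$ moduli $q$ occur; each lies in $[B^\alpha,B^\beta]$ and is a product of $O(1)$ distinct primes not dividing the leading coefficient of $f$;
\item[$(iii)$] each pair $(q,\xi)$ occurs in $O(1)$ cells, and each $q$ occurs in $O(q^w)$ cells.
\end{itemize}
The constants depend on $Z,w,\alpha,\beta$.
\end{prop}
\begin{proof}
Choose an integer $\ell\geq1$ with $\alpha(\ell+w+1)/\ell<\beta$, and put $\eta=\alpha/\ell$. Let $\mathcal P$ be a set of $K$ primes in $(B^\eta,2B^\eta]$, where the constant $K$ will be chosen later. We consider the subsets $I\subset\mathcal P$ with $\ell\leq|I|\leq\ell+w+1$. The moduli $q_I=\prod_{p\in I}p$ satisfy $(ii)$. Fix, once and for all, a choice of the polynomials in Lemma \ref{lem:det}.

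For each class $\xi$ modulo $q_I$ we define a set $\mathcal V(I,\xi)$ of subvarieties of $Z$, by induction on $|I|$. It is the smallest set which contains the components of $Z$, contains $\mathcal V(I',\xi\bmod q_{I'})$ for all $I'\subsetneq I$ with $|I'|\geq\ell$, and is closed under taking the components of
\begin{itemize}
\item[$(a)$] $Y\cap Y'$, for members $Y,Y'$;
\item[$(b)$] $Y\cap\{J_Y=0\}$, for a member $Y$ which is not small;
\item[$(c)$] $Y\cap\{G_{Y,\xi}=0\}$, for a member $Y$ which is not small and has $J_Y$ coprime to $q_I$ on $\xi$.
\end{itemize}
A new variety produced by one of these operations has smaller dimension than each of the varieties it comes from. By induction on $|I|$ and descending induction on the dimension, the number of members of $\mathcal V(I,\xi)$ and their degrees are bounded \emph{independently of $B$ and $K$}. Hence there is a constant $C$, independent of $K$, such that $|J_Y(P)|\leq B^C$ for every $P\in Z(B)$ and every member $Y$ which is not small.

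We take as cells the triples $(q_I,\xi,Y)$ for which $\xi$ meets $Z(B)$ and $Y\in\mathcal V(I,\xi)$ is small. The union of the conjugates of $Z$ is a fixed closed set over $\Q$, and has $O(p^w)$ points modulo a large prime $p$. This gives $(iii)$.

To prove $(i)$, fix $P\in Z(B)$. Let $Y_I$ be a member of $\mathcal V(I,P\bmod q_I)$ containing $P$, of least dimension. By $(a)$, it is contained in every other member through $P$. In particular
\begin{equation}\label{eq:mono}
Y_I\subset Y_{I'}\qquad\text{if }I'\subset I.
\end{equation}
If $K$ is large enough in terms of $\ell,w,C,\eta$, then Ramsey's theorem gives a set $\mathcal P'\subset\mathcal P$, with more than $\ell+w+1+C/\eta$ elements, such that $\dim Y_I$ depends only on $|I|$ for $I\subset\mathcal P'$. As $|I|$ runs through its $w+2$ values, this dimension is nonincreasing and lies in $\{0,\dots,w\}$. So it is the same for two consecutive sizes $j$ and $j+1$.

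If $I,I'\subset\mathcal P'$ have size $j$ and $|I\cup I'|=j+1$, then \eqref{eq:mono} gives $Y_I=Y_{I\cup I'}=Y_{I'}$. Exchanging one prime at a time, we see that all the $Y_I$ with $I\subset\mathcal P'$ and $|I|=j$ equal a single variety $Y$.

Suppose that $Y$ is not small. By $(b)$ and minimality, $J_Y(P)\neq0$. Hence at most $C/\eta$ primes of $\mathcal P$ divide $J_Y(P)$, and we can choose $I\subset\mathcal P'$ of size $j$ avoiding them. Then $(c)$ gives a member of $\mathcal V(I,P\bmod q_I)$ through $P$ which is strictly contained in $Y=Y_I$. This contradicts minimality, so $Y$ is small and $(i)$ follows.
\end{proof}

\section{Subvarieties of small degree}\label{sec:geo}
\subsection*{Notation and statement}
We treat two situations together:
\[
X_0=X,\quad M=n+2;\qquad\text{or}\qquad X_0=X\cap\{t=0\},\quad M=n+1.
\]
The number $\sigma$ is as in Theorem \ref{thm:gen}. By Euler's identity, $\sigma=0$ if $F$ is a form and $V(F)$ is smooth.

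\begin{prop}\label{prop:geo}
Let $r\geq1$, and let $W$ be the Zariski closure of the union of a nonempty set $\mathcal Y$ of small $r$-dimensional subvarieties of $X_0$.
\begin{itemize}
\item[$(i)$] One has $\dim W\leq M+\sigma-r$.
\item[$(ii)$] If $F$ is a form, $\sigma=0$, and no member of $\mathcal Y$ meets $\pi^{-1}(0)$, then $\dim W\leq M-1-r$.
\end{itemize}
\end{prop}

\subsection*{Remarks and related works}
Starr proved that a smooth projective hypersurface of degree at least $3$ contains finitely many linear spaces of half its dimension (\cite[Appendix]{BHB}). Families of linear spaces on smooth hypersurfaces are studied further by Beheshti and Riedl \cite{BR}. As is usual in such questions, we regard deformations of a subvariety as linear relations between the partial derivatives of the equation. For a small variety the coefficients of these relations grow more slowly than $\nabla F$, and this limits their number.

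\subsection*{Proof of Proposition \ref{prop:geo}}
\subsubsection*{A generic member}
Replacing $W$ by a component, and $\mathcal Y$ by the members contained in it, we may assume that $W$ is irreducible. Put $w=\dim W$. Small varieties have bounded degree. By the theory of Chow varieties, the small $r$-dimensional subvarieties of $W$ therefore form a constructible family over $\Qb$; in case $(ii)$ we keep only those which avoid $\pi^{-1}(0)$. The union of this family is constructible and dense in $W$, so it contains a point of $W(\CC)$ which is generic over $\Qb$.

Let $Y$ be a complex member of the family through this point, and put $\mu=\mu(Y)<\delta$. A polynomial over $\Qb$ which vanishes on $Y$ vanishes on $W$. Hence the functions $x_0,\dots,x_n,t\in\CC(Y)$ generate a field of transcendence degree $w$ over $\Qb$.

After a rational linear change of the variables $\x$, we may assume that Lemma \ref{lem:proj} holds with $\uu=(x_0,\dots,x_{r-1})$. Adjoining these functions to a transcendence basis of $\CC$ over $\Q$, we obtain a transcendence basis of $\CC(Y)$ over $\Q$. The corresponding partial derivatives $\partial$ are derivations of $\CC(Y)$. They map $\CC[\uu]$ to itself without raising degrees. By the Jacobian criterion, there are $w$ of them for which the matrix $\mathcal M$ with rows
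\[
(\partial x_0,\dots,\partial x_n,\partial t)
\]
has rank $w$. Write $\gamma_j=\partial F/\partial X_j$. Differentiating the equation of $X$ gives
\begin{equation}\label{eq:rel}
\sum_{j=0}^n\gamma_j\,\partial x_j-f'(t)\,\partial t=0.
\end{equation}

\subsubsection*{Growth of the minors}
Say that a function has \emph{order} $A$ if it is regular on $Y$ and is $O_Y((1+|\x|)^A)$ on $Y(\CC)$. Let $z$ be one of $x_r,\dots,x_n,t$. Put $\omega=e/d$ if $z=t$, and $\omega=1$ otherwise. Let $P_z(\uu,T)\in\CC[\uu][T]$ be the minimal polynomial of $z$ over $\CC(\uu)$, of degree $m\leq\mu$ in $T$. By Lemma \ref{lem:proj} and \eqref{eq:t}, its roots are $O_Y((1+|\uu|)^\omega)$. So the coefficient of $T^{m-i}$ has degree at most $i\omega$.

Write $P_z'$ for the derivative in $T$, and $P_z^\partial$ for the result of applying $\partial$ to the coefficients. Then
\[
P_z'(\uu,z)\,\partial z=-P_z^\partial(\uu,z).
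\]
Both $P_z'(\uu,z)$ and $P_z^\partial(\uu,z)$ have order $\mu\omega$, and the first is not identically zero. The first $r$ columns of $\mathcal M$ are constant. Hence every $w\times w$ minor of $\mathcal M$, multiplied by $\prod_zP_z'(\uu,z)$, has order
\[
A:=\mu(n+1-r+e/d)\leq\mu(n+e/d)<e-1.
\]
The last inequality is the condition $\mu<\delta$.

Choose $w$ independent columns of $\mathcal M$, including the last column if it is nonzero. Let $I\subset\{0,\dots,n\}$ index the unchosen columns among the first $n+1$. Then $|I|=n+2-w$ if the last column is nonzero, and $|I|=n+1-w$ if it is zero. The latter happens when $X_0=X\cap\{t=0\}$, so in both situations $|I|\leq M-w$. Cramer's rule applied to \eqref{eq:rel} gives functions $\Delta\neq0$ and $\Delta_{ij}$, all of order $A$, with
\begin{equation}\label{eq:cramer}
\Delta\gamma_j=\sum_{i\in I}\Delta_{ij}\gamma_i\qquad(0\leq j\leq n).
\end{equation}

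\subsubsection*{End of the proof}
Fix $P\in Y(\CC)$ with $\Delta(P)\neq0$. We use the fact that a regular function on an irreducible affine curve which tends to $0$ at infinity is identically zero.

For $(i)$ it suffices to show that $|I|+\sigma\geq r$. Choose linear forms $l_1,\dots,l_\sigma$ whose only common zero with $\nabla F_e$ is the origin. On any set where the $l_i$ are constant, compactness gives $|\nabla F(\x)|\gg|\x|^{e-1}$ for large $|\x|$. If $|I|+\sigma<r$, there is an irreducible curve $C\subset Y$ through $P$ on which the $l_i$ and the $\gamma_i$ with $i\in I$ are constant. By \eqref{eq:cramer}, $|\Delta|\ll|\x|^{A-e+1}$ on $C$ as $|\x|\to\infty$. Thus $\Delta$ vanishes on $C$, which contradicts the choice of $P$.

For $(ii)$ it suffices to show that $|I|>r$. Here $\nabla F$ has no zero on $Y$, so \eqref{eq:cramer} shows that $\gamma_{i_0}(P)\neq0$ for some $i_0\in I$. Put $a_i=\gamma_i(P)/\gamma_{i_0}(P)$. If $|I|\leq r$, the $|I|-1$ equations $\gamma_i=a_i\gamma_{i_0}$, for $i\in I\setminus\{i_0\}$, hold on an irreducible curve $C\subset Y$ through $P$. On $C$ the rational function $g=\Delta/\gamma_{i_0}$ satisfies
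\[
g\gamma_j=\sum_{i\in I}a_i\Delta_{ij}\qquad(0\leq j\leq n).
\]
The $\gamma_j$ have no common zero on $C$, so $g$ is regular. Moreover $|g|\ll|\x|^{A-e+1}$ at infinity. Hence $g=0$, although $g(P)\neq0$. This contradiction completes the proof.\qed

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:gen} and \ref{thm:hyp}}\label{sec:proof}
We may assume that $\delta\geq2$, since Theorem \ref{thm:gen} is trivial otherwise. Put $Z_0=X_0$. For $r\geq1$, let $Z_r$ be the Zariski closure of the union of all small $r$-dimensional subvarieties of $X_0$. These sets do not depend on $B$. By Proposition \ref{prop:geo}, if $Z_r$ is nonempty then
\begin{equation}\label{eq:dim}
r\leq\dim Z_r\leq M+\sigma-r.
\end{equation}
Let $N_r(B)$ be the number of points of $Z_r(B)$ which lie in no $Z_{r'}$ with $r'>r$. Then $|X_0(B)|=\sum_rN_r(B)$.

\begin{lem}\label{lem:strata}
If $Z_r$ is nonempty and $w\geq\dim Z_r$, then $N_r(B)\ll B^{r+(w-r)\delta^{-1/w}+\eps}$.
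\end{lem}
\begin{proof}
Apply Proposition \ref{prop:cover} to $Z_r$, with $\beta$ close to $\delta^{-1/w}$. A small subvariety of $X_0$ through a point counted by $N_r(B)$ has dimension at most $r$. By Lemma \ref{lem:proj}, each modulus $q$ therefore contributes $O(q^w(B/q)^r)$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:gen}}
Take $X_0=X$. By \eqref{eq:dim} we may apply Lemma \ref{lem:strata} with $w=\min\{n+1,\,n+2+\sigma-r\}$. This gives $N_r(B)\ll B^{r+(w-r)\theta+\eps}$. As a function of $r$, the quantity $r+(w-r)\theta$ has slope $1-\theta>0$ for $r\leq\sigma+1$, and slope $1-2\theta\leq0$ for $r\geq\sigma+1$. Its maximum is $\sigma+1+(n-\sigma)\theta$.\qed

\subsubsection*{Reduction to the middle dimension}
From now on $F$ is a form with $V(F)$ smooth. For Theorem \ref{thm:main} we take $X_0=X$. The hypotheses give $2^{n+5}(n+e/d)\leq e$, so $(2^{n+5}-1)(n+e/d)<e-1$. For Theorem \ref{thm:hyp} we take $f=T^d+b$ and $X_0=X\cap\{t=0\}$. Since $(2^{n+4}-1)n\leq e-2$, we can choose $d$ so large that $(2^{n+4}-1)(n+e/d)<e-1$. In both cases
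\[
\delta\geq2^{M+3},\qquad k=\lfloor M/2\rfloor,
\]
and we have to estimate $|\pi(X_0(B))|$. By \eqref{eq:dim}, $Z_r$ is empty for $r>k$, and $\dim Z_k\leq k+1$. Note also that
\begin{equation}\label{eq:quarter}
\delta^{-1/(k+1)}<\tfrac14 .
\end{equation}

\begin{lem}\label{lem:low}
For $0\leq r<k$ we have $N_r(B)\ll B^{k-1/4+\eps}$.
\end{lem}
\begin{proof}
Put $j=M-2r\geq2$ and apply Lemma \ref{lem:strata} with $w=M-r=j+r$. If $j=2$, then $r=k-1$ and $w=k+1$, and the result follows from \eqref{eq:quarter}. If $j\geq3$, then
\[
\frac{M+3}w=\frac{j+3+2r}{j+r}\geq\frac{j+3}j,
\]
so $\delta^{-1/w}\leq\frac12\,8^{-1/j}$. The function $j(1-8^{-1/j})$ is increasing and equals $3/2$ at $j=3$. Therefore
\[
r+j\delta^{-1/w}\leq\frac M2-\frac j2(1-8^{-1/j})\leq\frac M2-\frac34\leq k-\frac14.\qedhere
\]
\end{proof}

It remains to count the points of $Z_k$. By \eqref{eq:quarter} we can fix $\alpha,\beta$ with
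\begin{equation}\label{eq:ab}
\delta^{-1/(k+1)}<\alpha<\beta<\tfrac14,\qquad(k+1)\beta-k\alpha\leq\tfrac14 .
\end{equation}
In the rest of the paper, cells are those given by Proposition \ref{prop:cover} for $Z=Z_k$, $w=k+1$ and these $\alpha,\beta$.

\subsubsection*{Planes}
A \emph{plane} is a $k$-dimensional variety $Y\subset X_0$ which is defined over $\Q$, has $\mu(Y)=1$, and contains an integer point. Planes are small, so they lie in $Z_k$. By Proposition \ref{prop:geo}$(ii)$ and the inequality $M-1-k\leq k$, all but finitely many planes meet $\pi^{-1}(0)$.

For a plane $Y$, the image $\Lambda=\pi(Y)$ is an affine subspace, and $Y\to\Lambda$ is finite and birational, hence an isomorphism. So $Y$ is the graph of a polynomial $\tau$ on $\Lambda$, with rational coefficients and degree at most $e$. The set $\Lambda\cap\Z^{n+1}$ is a coset of a primitive lattice $\Gamma$ of rank $k$. We denote its covolume by $H(Y)=H(\Lambda)$. Let $\Lambda^*$ be the projection of the set of integer points on all planes above $\Lambda$.

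\begin{lem}\label{lem:plane}
The following estimates hold uniformly for all planes $Y$, with $\Lambda=\pi(Y)$.
\begin{itemize}
\item[$(i)$] There are constants $c_Y,c_\Lambda\asymp H(Y)^{-1}$ such that
\[
|Y(B)|=c_YB^k+O(B^{k-1}),\qquad|\Lambda^*\cap[-B,B]^{n+1}|=c_\Lambda B^k+O(B^{k-1}).
\]
\item[$(ii)$] If $q$ is the modulus of a cell, then $Y(B)$ meets $O(q^k)$ classes modulo $q$. Each of them contains $O\big((B/q)^kH(Y)^{-1}+(B/q)^{k-1}\big)$ points of $Y(B)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $a$ be the leading coefficient of $f$. For $\x\in\Lambda\cap\Z^{n+1}$, the rational number $a\tau(\x)$ is an algebraic integer. So $a\tau$ is integer valued, and $e!\,a\tau$ has integer coefficients in lattice coordinates. Thus $\pi(Y(\Z))$ and $\Lambda^*$ are nonempty unions of cosets of $e!\,a\Gamma$.

Choose a reduced basis of $\Gamma$. Its vectors have length at least $1$, so in the corresponding coordinates $\Lambda\cap[-B,B]^{n+1}$ is a convex set of diameter $O(B)$. Hence, for $1\leq q\ll B$, a coset of $q\Gamma$ in $\Lambda$ has
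\[
\frac{\operatorname{vol}(\Lambda\cap[-B,B]^{n+1})}{q^kH(Y)}+O((B/q)^{k-1})
\]
points in this set. If $0\in\Lambda$, the volume is $v_\Lambda B^k$ with $v_\Lambda\asymp1$. For the finitely many other $\Lambda$ it is $v_\Lambda B^k+O(B^{k-1})$ with $v_\Lambda>0$. This proves $(i)$. Since $\Gamma$ is primitive, it also proves the second assertion of $(ii)$. Finally $\x$ takes at most $q^k$ values modulo $q$, and by Proposition \ref{prop:cover}$(ii)$ the congruence $f(t)\equiv F(\x)\bmod q$ has $O(1)$ solutions for each of them.
\end{proof}

There may be infinitely many planes, but they are sparse.

\begin{lem}\label{lem:count}
For $R\geq1$ there are $O(R^{1/3})$ planes with $H(Y)\leq R$. Consequently $\sum_{H(Y)>R}H(Y)^{-1}\ll R^{-2/3}$.
\end{lem}
\begin{proof}
We may assume that $R$ is large. Consider the cells for $B=R^{4/3}$, and let $Y$ be a plane with $H(Y)\leq R$. By Lemma \ref{lem:plane}$(i)$ we have $|Y(B)|\gg B^k/H(Y)\geq B^{k-3/4}$.

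If $(q,\xi,Y')$ is a cell with $Y'\neq Y$, then $Y\cap Y'$ has bounded degree and dimension less than $k$, because $\dim Y'\leq k$. By Lemmas \ref{lem:proj} and \ref{lem:plane}$(ii)$, such cells contain in total
\[
\ll\max_q\,q^k(B/q)^{k-1}\leq B^{k-1+\beta}=o(B^{k-3/4})
\]
points of $Y(B)$. Since $B/q\geq R\geq H(Y)$, a cell $(q,\xi,Y)$ contains $O(B^{k-k\alpha}/H(Y))$ points of $Y(B)$. So $Y$ occurs in $\gg B^{k\alpha}$ cells. There are $O(B^{(k+1)\beta})$ cells in all. By \eqref{eq:ab}, the number of such planes is $O(B^{1/4})=O(R^{1/3})$. The second assertion follows by dyadic summation.
\end{proof}

\subsubsection*{End of the proofs of Theorems \ref{thm:main} and \ref{thm:hyp}}
Put $R=B^{3/4}$. By Lemma \ref{lem:low}, all but $O(B^{k-1/4+\eps})$ points of $X_0(B)$ lie in $Z_k$, and hence in a cell $(q,\xi,Y)$.

Suppose first that $Y$ is not a plane. If it contains an integer point, then either $\dim Y<k$ or Lemma \ref{lem:half} applies. These cells therefore contain
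\[
\ll\max_q\,q^{k+1}(B/q)^{k-1/2}B^\eps\leq B^{k-\frac12+\frac32\beta+\eps}\ll B^{k-\frac18}
\]
points, if $\eps$ is small enough. By Lemmas \ref{lem:plane}$(ii)$ and \ref{lem:count}, the cells in which $Y$ is a plane with $H(Y)>R$ contain
\[
\ll\max_q\,q^{k+1}(B/q)^{k-1}+B^k\sum_{H(Y)>R}\frac1{H(Y)}\ll B^{k-\frac12}
\]
points.

Up to an error $O(B^{k-1/8})$, the quantity $|\pi(X_0(B))|$ is thus the number of points of $[-B,B]^{n+1}$ in the union of the sets $\Lambda^*$ with $H(\Lambda)\leq R$. There are $O(R^{1/3})$ such $\Lambda$, and two distinct ones share $O(B^{k-1})$ integer points in the box. Lemma \ref{lem:plane}$(i)$ now gives
\[
|\pi(X_0(B))|=B^k\sum_{H(\Lambda)\leq R}c_\Lambda+O(R^{2/3}B^{k-1}+B^{k-\frac18}).
\]
By Lemma \ref{lem:count} the series $c:=\sum_\Lambda c_\Lambda$ converges, and its tail beyond $R$ is $O(R^{-2/3})=O(B^{-1/2})$. Hence
\[
|\pi(X_0(B))|=cB^k+O(B^{k-\frac18}).
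\]
Finally, $c>0$ if and only if a plane exists. For $X_0=X$ this is the condition in Theorem \ref{thm:main}.\qed

\begin{thebibliography}{BCSSV}
\bibitem[BR21]{BR} R. Beheshti and E. Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. 170 (2021).
\bibitem[BP89]{BP89} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem[Bon21]{Bon} D. Bonolis, \emph{A polynomial sieve and sums of Deligne type}, Int. Math. Res. Not. (2021).
\bibitem[BP24]{BP24} D. Bonolis and L. B. Pierce, \emph{Application of a polynomial sieve: beyond separation of variables}, Algebra Number Theory 18 (2024).
\bibitem[BPW25]{BPW} D. Bonolis, L. B. Pierce and K. Woo, \emph{Counting integral points in thin sets of type II: singularities, sieves, and stratification}, arXiv:2505.11226.
\bibitem[BHB06]{BHB} T. D. Browning and D. R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces, II}, with an appendix by J. M. Starr, Proc. London Math. Soc. 93 (2006).
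\bibitem[BCSSV]{BCSSV} T. Buggenhout, R. Cluckers, P. Salberger, T. Santens and F. Vermeulen, \emph{Serre's question on thin sets in projective space}, arXiv:2506.13471.
\bibitem[DW26]{DW} Y. Diao and L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.
\bibitem[HB02]{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem[HP12]{HP12} D. R. Heath-Brown and L. B. Pierce, \emph{Counting rational points on smooth cyclic covers}, J. Number Theory 132 (2012).
\bibitem[Pil95]{Pil} J. Pila, \emph{Density of integral and rational points on varieties}, Ast\'erisque 228 (1995).
\bibitem[Sal23]{Sal23} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. 126 (2023).
\bibitem[SW10]{SW} P. Salberger and T. D. Wooley, \emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums}, J. London Math. Soc. 82 (2010).
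\bibitem[Ver25]{Ver} M. Verzobio, \emph{Counting rational points on smooth hypersurfaces with high degree}, arXiv:2503.19451.
\end{thebibliography}
\end{document}
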